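\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Proper holomorphic mappings in $\C^2$]{Estimates of the Kobayashi metric and boundary regularity of proper holomorphic mappings in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every proper holomorphic mapping between smoothly bounded pseudoconvex domains in $\C^2$ extends smoothly to the boundary. The domains need not be of finite type or satisfy condition R, and the mapping is not assumed to be injective or continuous up to the boundary. The proof rests on estimates of the Kobayashi metric which hold on all such domains up to subpolynomial factors.
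\end{abstract}

\maketitle

\section{Introduction}

A principal use of boundary estimates for invariant metrics is to extend holomorphic mappings to the boundary. Balogh and Bonk \cite{BB} did this for strongly pseudoconvex domains. Wang \cite{Wa} estimated the Kobayashi distance on convex domains of finite type and deduced a Lipschitz estimate for proper mappings with respect to McNeal's pseudodistance. Such arguments need a metric which blows up in every direction, so they give nothing when the boundary contains analytic discs.

The underlying question is whether every proper holomorphic mapping between smoothly bounded pseudoconvex domains is smooth up to the boundary; see the survey \cite{PSS}. Fefferman \cite{Fe} proved this for biholomorphisms of strongly pseudoconvex domains. After the work of Bell and Ligocka \cite{BL} and Bell \cite{Be1,Be2}, Bell and Catlin \cite{BC} and Diederich and Forn\ae ss \cite{DF2} proved it when the source satisfies condition R. Bell \cite{Be3} gave a local version. However, Christ \cite{Ch}, building on Barrett \cite{Ba}, showed that condition R fails for the worm domains in $\C^2$. Without condition R there are results for biholomorphisms under additional regularity hypotheses \cite{Le,Kr}.

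We answer the question in dimension two.

\begin{thm}\label{main}
Let $\Omega_1,\Omega_2\subset\C^2$ be bounded pseudoconvex domains with $C^\infty$ boundary. Then every proper holomorphic map $f:\Omega_1\to\Omega_2$ extends to a $C^\infty$ map on $\overline\Omega_1$.
\end{thm}

By a maximum principle, it suffices to estimate $f$ at points where the Levi form is felt at the scale of the Kobayashi metric. Where the tangential scale is polynomially small, a rescaled form of Bell's argument applies. The difficulty is at the remaining points, which lie near the edges of almost Levi flat regions. There we pull back the normal vector field of $\Omega_2$. Although it may have poles on the branch locus, we show that it is approximately polynomial in the normal variable. This leaves three possibilities: $f$ respects the normal direction, it exchanges normal and tangential directions as in a bidisc, or it behaves like an inversion. The second contradicts the finite multiplicity of $f$, and the third contradicts properness. In the first case we use the reflection method of Webster \cite{We} and Pinchuk and Khasanov \cite{PK}.

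As an application we obtain the following. Here $\lambda_i$ is the Levi form of $\partial\Omega_i$ on a unit complex tangent vector.

\begin{cor}\label{cor}
In the situation of Theorem \ref{main}, $\operatorname{dist}(f(z),\partial\Omega_2)\asymp\operatorname{dist}(z,\partial\Omega_1)$ on $\Omega_1$, and $(\lambda_2\circ f)\,|\det f'|^2\asymp\lambda_1$ on $\partial\Omega_1$.
\end{cor}

Section 2 contains notation, the results we quote, and estimates for analytic discs. Section 3 treats the Kobayashi metric, and Section 4 the Jacobian of $f$. We study the pulled back normal field in Section 5, exclude inversions in Section 6, and finish the proofs in Section 7.

\section{Preliminaries}

\subsection{Notation}\

(1) $\Omega\subset\C^2$ is a smoothly bounded pseudoconvex domain. The \emph{depth} $d$ is a smooth function, positive exactly on $\Omega$, which equals the signed distance near $\partial\Omega$. There $N$ is the normal $(1,0)$ field with $\partial d(N)=1$, and $L$ is a unit field with $\partial d(L)=0$. We write $X=X_\nu N+X_\tau L$, and $\|X\|$ for the Kobayashi metric.

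(2) Put $H(X)=-\sum d_{j\bar k}X^j\bar X^k$. Let $\lambda(z)\ge0$ be the value of $H(L)$ at the nearest boundary point. Then $H(L)=\lambda+O(|d|)$, and $\sqrt\lambda$ is Lipschitz. Let $\alpha$ be D'Angelo's real $1$-form, with $(0,1)$ part
\begin{equation}\label{adef}
a(X)=\sum d_{j\bar k}N^j\bar X^k=-\partial d(\partial_{\bar X}N).
\end{equation}

(3) The map $f$ is as in Theorem \ref{main}, $n$ is its multiplicity, and $J=\det f'$. Indices $1,2$ refer to the two domains. We often write $d_2$ for $d_2\circ f$, and similarly for other functions.

(4) We argue with sequences of points tending to the boundary, suppress the index, and pass to subsequences freely. The depth of the point is $\delta\to0$. All other depths in an argument lie between two fixed powers of $\delta$. A quantity is \emph{moderate} if it is $O(\delta^{-\eps})$ for every $\eps>0$, \emph{negligible} if it is $O(\delta^c)$ for some $c>0$, and \emph{appreciable} if its reciprocal is moderate. Along a subsequence every quantity is negligible or appreciable. We write $\approx$ for equality up to a negligible error.

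The letter $M$ denotes moderate bounds which depend on $\delta$ but not on the points, while $\Lambda$ denotes moderate bounds which may depend on the sequence. Both may change from line to line and depend on the number of derivatives taken.

(5) A function on a region of unit size is \emph{tame} if, for one constant $C$, each of its derivatives is $O(\delta^{-C})$. By interpolation, if a tame function is bounded by $S\geq\delta^{C'}$, then its derivatives are bounded by moderate multiples of $S$. In particular, a relation $\approx$ between tame functions may be differentiated. The same holds on regions of appreciable size.

\subsection{Known results}

\begin{thm}\label{known}
\begin{enumerate}
\item[(a)] \cite{DF1,Ra} There are $\eta>0$ and a negative plurisubharmonic function on $\Omega$ comparable to $-d^\eta$. For small $\eta$, also $d_1^{1/\eta}\lesssim d_2\circ f\lesssim d_1^\eta$.
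\item[(b)] \cite{Be1,Be2,BC} For every polynomial $h$ and every $k$, the function $J\cdot h\circ f$ is the Bergman projection of a function in $C^k(\overline\Omega_1)$.
\item[(c)] \cite{BC,DF2} Let $u,g$ be bounded holomorphic functions on $\Omega$ with $ug^j\in C^\infty(\overline\Omega)$ for all $j\ge0$. If $u$ vanishes to infinite order at no boundary point, then $g\in C^\infty(\overline\Omega)$.
\item[(d)] \cite{OT} For $z\in\Omega$ there is a holomorphic $h$ of unit $L^2$ norm with $|h(z)|\gtrsim1/d(z)$.
\item[(e)] \cite{Ko,KN} Let $G$ range over smoothly bounded pseudoconvex domains in $\C^2$ whose defining functions converge in $C^\infty$ on the ball $B_3$ to that of a hypersurface of finite type. Then their Bergman projections satisfy
$$\|\mathcal B\varphi\|_{C^k(G\cap B_1)}\le C_k(1+\operatorname{diam}G)\big(\|\varphi\|_{C^{k+6}(G\cap B_3)}+\|\varphi\|_{L^2(G)}\big).$$
\end{enumerate}
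\end{thm}

Part (e) is the local subelliptic estimate for $\psi=\Box^{-1}\bar\partial\varphi$, combined with $\mathcal B\varphi=\varphi-\bar\partial^*\psi$ and H\"ormander's bound $\|\psi\|\lesssim\operatorname{diam}G\,\|\varphi\|$. Its constants are stable under small smooth perturbations; compare its use under scaling in \cite{Mc}.

\subsection{Analytic discs}
In this subsection $h:\D\to\Omega$ is holomorphic and $\delta=d(h(0))$. Estimates like the next one, obtained from a mean value bound, appear in Edigarian \cite{Ed}.

\begin{lemma}\label{disc}
On each compact subset of $\D$ we have $\delta/M\le d\circ h\le M\delta$, $|\nabla^k(d\circ h)|\le M\delta$ and $|h'_\nu|+\lambda|h'_\tau|^2\le M\delta$.
\end{lemma}

\begin{proof}
Theorem \ref{known}(a) gives $\int_\D(d\circ h)^\eta\lesssim\delta^\eta$. The Cauchy estimates bound $d\circ h$ locally in every $C^k$ norm. Interpolation gives the upper bounds for $d\circ h$ and its derivatives. Composing $h$ with automorphisms of $\D$ gives the lower bound. Finally, $h'_\nu=(d\circ h)_\sigma$ and $H(h')=-(d\circ h)_{\sigma\bar\sigma}$.
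\end{proof}

Boas and Straube \cite{BS} showed that $\alpha$ is closed in Levi null directions. We need a quantitative version.

\begin{lemma}\label{gauge}
On each smaller disc, $h^*d\alpha=O(M\delta^{1/2})$. Hence there is a real $\kappa$ with $d\kappa+h^*\alpha=O(M\delta^{1/2})$ in every $C^k$ norm. It satisfies $|\Delta\kappa|\lesssim|h'|^2+M\delta^{1/2}$ and
\begin{equation}\label{lap}
(e^\kappa d\circ h)_{\sigma\bar\sigma}=-e^\kappa\big(\lambda|h'_\tau|^2+O(M\delta^{3/2})\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $E(X)=\sum\partial_l(d_{j\bar k}N^j)X^l\bar X^k$ and $\Theta=E(L)-|a(L)|^2$. For small complex $t$, the vector $L-t\partial_LN+\bar t\,\overline{a(L)}N$ is complex tangential at $z-tN$ up to $O(|t|^2)$. The value of $H$ on it is $H(L)+2\Re(t\Theta)+O(|t|^2)$. The point $z-tN$ is on $\partial\Omega$ for $t=d/2$, and for suitable $t=d/2+iy+O(d^2+y^2)$ with $y$ real and small. Pseudoconvexity, with $y\asymp\pm(\lambda^{1/2}+d)$, therefore gives
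$$H(L)+d\Re\Theta=\lambda+O(d\lambda+d^2),\qquad|\Im\Theta|\lesssim\lambda^{1/2}+d .$$
Now $h^*d\alpha=2i\Im E(h')\,d\sigma\wedge d\bar\sigma$, so the first claim follows from Lemma \ref{disc}. Define $\kappa$ by radial integration. Then $\kappa_{\bar\sigma}=-a(h')$ and $\kappa_{\sigma\bar\sigma}=-\Re E(h')$ up to $O(M\delta^{1/2})$. On expanding the left side of \eqref{lap}, the terms $2\Re(h'_\nu a(h'))$ cancel. What remains is $-e^\kappa|h'_\tau|^2(H(L)+d\Re\Theta)$, up to the stated error.
\end{proof}

Along any path we put $\kappa=\mathrm{const}-\int\alpha$ and call $e^\kappa d$ the \emph{corrected depth}. The change of $\kappa$ is at most a constant times the Euclidean length. For a holomorphic map of a bidisc into $\Omega$ the pull back of $d\alpha$ is again negligible. Its $(1,1)$ part is controlled by Lemma \ref{gauge}, and its other parts by the Jacobian, which is $O(M\delta)$. So $\kappa$ is defined there too, up to a constant and a negligible error.

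\begin{lemma}\label{harnack}
There is $c>0$ such that, if $R=(1-|\sigma|)^{-1}\le\delta^{-c}$, then the depths of $h(0)$ and $h(\sigma)$ differ by a factor at most $MR^C$, and their corrected depths by a factor at most $MR$.
\end{lemma}

\begin{proof}
Compare the function of Theorem \ref{known}(a) with $\log|\sigma|$ on $|\sigma|\geq1/2$, using Lemma \ref{disc}. Exchanging the two points completes the first claim. By \eqref{lap}, on the disc of radius $1-1/(2R)$ the corrected depth, normalized at $0$, is superharmonic up to a negligible error. The same comparison gives the second claim.
\end{proof}

\section{Estimates of the Kobayashi metric}

\subsection{The tangential radius}
Put $r(z)=1/\|L\|$. It is continuous, since $\Omega$ is taut, and $d^{1/2}\lesssim r\lesssim1$.

\begin{lemma}\label{norm}
$M^{-1}\|X\|\le|X_\nu|/d+|X_\tau|/r\le M\|X\|$.
\end{lemma}

\begin{proof}
Take a disc $h$ centered at $z$ with $h'(0)=rL/2$. By Lemma \ref{disc}, the map
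\begin{equation}\label{chart}
(s,\sigma)\mapsto h(\sigma/M)+s\,\delta N(z)/10
\end{equation}
sends the bidisc into $\Omega$. This gives the first inequality. Conversely, if $h'(0)=X$, then $|X_\nu|\le M\delta$, and $h(\sigma)-\sigma X_\nu N(z)\in\Omega$ for $|\sigma|\le1/M$. Hence $|X_\tau|\le Mr$.
\end{proof}

We use Catlin's coordinates \cite{Ca} of order $m$ at $z$. There is a polynomial curve $\Gamma(w)=z+wL+\sum_{j=2}^m\gamma_jw^jN$, with bounded coefficients, such that
$$d(\Gamma(w))=\delta-P(w)+O(|w|^{m+1}).$$
Here $P$ is a real polynomial of degree at most $m$ without harmonic terms. The point $\Gamma(w)+sN(z)$ has coordinates $(s,w)$. Put $[P]_\rho=\sup_{|w|\le\rho}|P|$. Differentiation gives, for $|w|\le\rho$,
\begin{equation}\label{Pww}
P_{w\bar w}=(1+O(\rho))\lambda(\Gamma(w))+O(\delta+[P]_\rho/\rho+\rho^{m-1}).
\end{equation}

\begin{lemma}\label{box}
Fix $\eps>0$ and $m\ge4/\eps$. Let $\rho\le\delta^\eps$ and $\delta\le t\le\delta^{9/10}$, and let $T\geq1$ be moderate. Suppose that a path from $z$ has Kobayashi length at most $T$, Euclidean length at most $\rho$, and depth at most $t$. Then $|s|\lesssim MTt+[P]_\rho$ on it. If $r\ge\rho/T$ at its end point, then $[P]_\rho\le(MT)^{C}t$, where $C=C(m)$.
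\end{lemma}

\begin{proof}
We have $d_s=1+O(\rho)$ and $|d_w|\lesssim[P]_\rho/\rho+|s|+\rho^m$. The integral of $|\partial d|$ along the path is at most $MTt$. The first claim follows.

For the second we may assume $\rho\ge t^{1/2}$. Put $\rho_1=\rho/T$ and $\ell=\log(1/\delta)$. Take a disc $h$ centered at the end point with $h'(0)=\rho_1L/2$. Let $b\le1/2$ be the largest radius on which $|h-h(0)|\le\rho_1$. There is $|\sigma_0|\le b$ with $|h'(\sigma_0)|\gtrsim\rho_1/b$. By the three circles theorem, $|h-h(0)|\lesssim\rho_1$ for $|\sigma|\le b(1+1/\ell)$. So $h'$ is almost constant on a disc of radius $\asymp b/\ell^2$ about $\sigma_0$.

On that disc $|h'_\nu|\le Mt\ll|h'|$ and $\lambda\le Mt/\rho_1^2$, by Lemma \ref{disc}. Its image under $w\circ h$ contains a disc of radius $\asymp\rho_1/\ell^2$. Prolong the path along radii of $h$ and apply the first claim with $\rho'=C\ell\rho$. By \eqref{Pww}, $|P_{w\bar w}|\lesssim Mt/\rho_1^2+[P]_{\rho'}/\rho'$ on the latter disc. Since $P$ has bounded degree and no harmonic terms, $[P]_{\rho'}\le(MT)^C(t+\rho'[P]_{\rho'})$. The last term can be absorbed.
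\end{proof}

\begin{proposition}\label{growth}
Suppose that $z'$ is joined to $z$ by a path of moderate Kobayashi length $T$, on which the corrected depth is at most $K\le\delta^{-1/20}$ times its value at $z$. Then $r(z')\le\Lambda K^{1/2}r(z)$, where $\Lambda$ is moderate and depends only on $\delta$ and $T$. If $T\lesssim\log(1/\delta)$ we may take $\Lambda=M$.
\end{proposition}

\begin{proof}
Suppose that $r(z')\ge\delta^{-\eps}K^{1/2}r(z)$ for a fixed $\eps>0$. Put $\rho_0=\delta^{-\eps/2}K^{1/2}r(z)\lesssim\delta^{\eps/2}$, and stop the path when first $r=\rho_0$. Its Euclidean length is then at most $MT\rho_0$, which is negligible. So $d\le2K\delta$ on it, and Lemma \ref{box} gives $[P]_{\rho_0}\le(MT)^CK\delta$. As $P$ vanishes to second order, $\Gamma$ maps the disc of radius $\rho_0K^{-1/2}(MT)^{-C}$ into $\Omega$. This radius exceeds $r(z)$, a contradiction.
\end{proof}

In particular $r$ is constant up to a factor $M$ on compact parts of analytic discs. Restricting \eqref{chart} to a bidisc of radius $1/M$ and rescaling, we get a \emph{chart} at $z$. This is a holomorphic map $\Phi:\D^2\to\Omega$ with $\Phi(0)=z$ and $|X|/M\le\|\Phi'X\|\le M|X|$ everywhere.

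\subsection{Curved points}
By Lemma \ref{disc}, $\lambda r^2/d\le M$. We call a point (that is, a sequence) \emph{curved} if $\lambda r^2/d$ is appreciable, and \emph{wide} if $r$ is appreciable.

\begin{lemma}\label{near}
Suppose $\lambda(z)\gtrsim\delta$ and fix $m$. There is $\rho\le\delta^{1/m}$ such that $\delta/2\leq d\circ\Gamma\leq2\delta$ on $|w|\le\rho$, and $\lambda r^2/d\ge\delta^{3/m}$ on a fixed fraction of the disc $|w|\le\rho/2$.
\end{lemma}

\begin{proof}
Take the largest $\rho\le\delta^{1/m}$ with $[P]_\rho\le\delta/4$. Then $r\ge\rho/M$ on the half disc. The supremum of $\lambda\circ\Gamma$ there is $\gtrsim\delta^{1+2/m}\rho^{-2}$. This follows from the hypothesis if $\rho=\delta^{1/m}$, and from \eqref{Pww} otherwise. Since $\lambda\circ\Gamma$ is a polynomial of degree $m$ up to $o(\delta)$, it exceeds half its supremum on a fixed fraction of the half disc.
\end{proof}

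\begin{lemma}\label{select}
Let $G$ be a vector of holomorphic functions with $|G|\lesssim d^{-A}$. If $a>0$ and $d^a|G|$ is unbounded, then $d^a|G|\ge1$ along some curved sequence.
\end{lemma}

\begin{proof}
Maximize $\log|G|+a\log d+A\log\frac d{d+t}+A'|z|^2$. As $t\to0$ the maximum tends to infinity, so the maximum point tends to $\partial\Omega$. The complex Hessian in the direction $L$ gives $(a+A)H(L)\ge A'd$ there. Hence $\lambda\ge d$ if $A'$ is large. On the disc of Lemma \ref{near} our function is subharmonic up to a bounded term. So it is within $C(m)$ of its maximum at some point with $\lambda r^2/d\ge\delta^{3/m}$. Let $m\to\infty$ slowly.
\end{proof}

\begin{lemma}\label{caps}
For every $z$ there is $z'$ with $d(z')\asymp\delta$ and $\lambda r^2/d\ge1/M$ at $z'$, having the following property. For $0\le t\le\delta^{1/2}$, the points $z+tN(z)$ and $z'+tN(z')$ are joined by boundedly many analytic discs, of total hyperbolic length at most $\log M$.
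\end{lemma}

\begin{proof}
Use linear coordinates $(s,w)$ along $N,L$ at the nearest boundary point. Lift the radii of a fixed small disc $|w|\le\rho_0$ to complex tangential curves in $\partial\Omega$. They form a graph $s=S(w)$ with bounded derivatives. The pull back $\vartheta$ of $\partial d$ vanishes on radial vectors, and $d\vartheta=O(\lambda+|\vartheta|)$. By Gronwall's inequality, $|S_{\bar w}|\lesssim|\vartheta|\lesssim\sup\lambda$ on each concentric disc.

Let $c$ be small. If $\lambda(z)<c\delta$, let $\rho\le\rho_0$ be the largest radius on which $\lambda\le c\delta$. Correct $S$ by a Cauchy transform and translate inward. This gives an analytic disc through $z$, over $|w|<\rho$, of depth $\asymp\delta$. If $\rho=\rho_0$, move to a point of the half disc where $|z|^2$ has increased by a fixed amount, and start again. This can happen only boundedly often.

If $\rho<\rho_0$, then $\lambda=c\delta$ at some $w_0$ with $|w_0|=\rho$. Fix $\eps>0$. On the disc of radius $\min(\rho,\delta^\eps)$ internally tangent at $w_0$, $\lambda$ is a polynomial of bounded degree up to $o(\delta)$. So $\lambda\ge c_\eps\delta$ at some point with $1-|w|/\rho\gtrsim\delta^\eps$. Apply Lemma \ref{near} there (or at $z$, if $\lambda(z)\geq c\delta$), and let $\eps\to0$, $m\to\infty$ slowly.

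Each disc used has small diameter, so it stays in $\Omega$ when translated by $tN$, with $N$ taken at its center. Consecutive translates are at bounded distance in a Euclidean ball contained in $\Omega$.
\end{proof}

\subsection{Tubes}

\begin{lemma}\label{tube}
\textup{(a)} Let $h,\kappa$ be as in Lemma \ref{gauge}, with $\kappa(0)=0$. On a smaller disc there is a bounded holomorphic vector $\nu(\sigma)$ such that
$$e^\kappa d(h+s\nu)=e^\kappa d(h)+2\Re s+O(M\delta^{1/2}|s|+|s|^2),$$
with the corresponding bounds for derivatives.

\textup{(b)} Let $\lambda r^2/d\ge\delta^c$ at $z$, where $c\leq1/100$ is fixed or tends to zero slowly. There are $\delta^{1+8c}\le\delta_*\le\delta^{1+5c}$ and an injective holomorphic map
$$\Psi(s,\sigma)=h_0(\sigma)+\delta_*s\,\nu(\sigma),\qquad|\sigma|\le1,\quad|s|\le\delta^{-1/10},$$
with $\Psi(\delta/2\delta_*,0)=z$ and $\delta_*^{-1}e^{\kappa(\sigma)}d\circ\Psi=2\Re s-P(\sigma)+O(\delta^{1/4})$. Here $P=|\sigma|^2+o(1)$ in every $C^k$ norm, and the error bound holds for all derivatives in $(\delta^{1/10}s,\sigma)$.
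\end{lemma}

\begin{proof}
(a) The $\bar\sigma$ derivative of the covector $e^\kappa\partial d(h)$ is $O(M\delta^{1/2})$. On $N$ this is the definition of $\kappa$, and on $L$ it follows from $\lambda|h'_\tau|\le M\delta^{1/2}$. So this covector is within $M\delta^{1/2}$ of a holomorphic $\xi$ with $|\xi|\asymp1$. Put $\nu=\bar\xi/|\xi|^2+\chi\cdot(\xi_2,-\xi_1)$, and solve a scalar $\bar\partial$ equation for $\chi$ to make $\nu$ holomorphic. Then $\xi(\nu)=1$, and Taylor's formula applies.

(b) Apply (a) to a disc with $h'(0)=rL/2$, and replace $\sigma$ by $\delta^{3c}\sigma$. By \eqref{lap}, the coefficient of $|\sigma|^2$ in $e^\kappa d(h)$ is $-\delta_*$, with $\delta_*\asymp\lambda r^2\delta^{6c}$. The terms of order three and higher are $O(M\delta^{1+9c})$. Absorb the harmonic terms of order at most two by translating $s$, and rescale $s$. Injectivity holds because $h'$ and $\nu$ are almost constant and transversal, and $|h'|\gg\delta^{9/10}$.
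\end{proof}

We call these coordinates a \emph{tube} at $z$.

\section{The Jacobian}

Put $\mathfrak j=d_2r_2/(d_1r_1)$. Since $f$ decreases the Kobayashi metric, $|J|\le M\mathfrak j$. We call a point \emph{regular} if $|J|/\mathfrak j$ is appreciable. Equivalently, $f'$ distorts the Kobayashi metric by a moderate factor there.

The critical values of $f$ are the zeros of the holomorphic function $\mathcal D(w)=\prod_{f(z)=w}J(z)$. We have $|\mathcal D|\lesssim d_2^{-C}$. The inequality of means and a change of variables give $\int_{\Omega_2}|\mathcal D|^{-2/n}\le\operatorname{vol}\Omega_1$. Hence
\begin{equation}\label{Dlow}
\sup_B|\mathcal D|\gtrsim\rho^{2n}\quad\text{for every ball }B\subset\Omega_2\text{ of radius }\rho .
\end{equation}
We also use the H\"older continuity of roots of polynomials in the following form.

\smallskip
(H) \emph{A holomorphic function bounded by $1$ on a branched cover of the unit ball, of degree at most $n$, has oscillation $O(\rho^{1/n})$ on each component over the ball of radius $\rho$.}

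\begin{proposition}\label{open}
For every moderate $\Lambda$ there is a moderate $\Lambda'$, depending only on $\Lambda$ and $\delta$, such that within Kobayashi distance $1/\Lambda$ of any point $z$ there is a point where $|J|\ge\mathfrak j/\Lambda'$.
\end{proposition}

\begin{proof}
It suffices to find, for each fixed $\eps>0$, a point at negligible distance from $z$ where $|J|\ge\delta^{7\eps}\mathfrak j$. By \eqref{Dlow} and (H) we may move $z$ by $\delta^2$ and assume $|\mathcal D(f(z))|\ge\delta^C$.

Work in a chart at $f(z)$. On the ball of radius $\delta^{3\eps}$, $\mathcal D$ is a polynomial of bounded degree up to $o(\delta^C)$. So this ball contains a point $w_1$ at distance $\gtrsim\delta^{3\eps}$ from the zeros of $\mathcal D$. All branches of $f^{-1}$ are holomorphic that far from $w_1$. Hence $|J|\ge\delta^{7\eps}\mathfrak j$ at every preimage of $w_1$. We show that one of them is close to $z$.

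Let $D_j$ be the disc of radius $\delta^{j\eps}$ about $0$ in the line through $w_1$. Let $\Sigma_j$ be the component through $z$ of its preimage. By Jensen's formula $\mathcal D$ has boundedly many zeros in $D_1$. Any point of the component over $\frac12D_j$ can be reached from $z$ by lifting a path made of boundedly many segments and arcs, which run to these zeros and around them. Indeed, at most $n$ changes of sheet are needed.

The parts of such a path within $\delta^A$ of a zero, with $A$ large, lift to sets of diameter at most $\delta^2$, by (H). We replace those by segments. The rest has length $O(\log\log(1/\delta))$ in the hyperbolic metric of the punctured disc, because an annulus of modulus $\mu$ is crossed with length $O(1+\log^+\mu)$. The universal cover of the punctured disc lifts to $\Omega_1$. So the lifted path has Kobayashi length $O(\log\log(1/\delta))$.

By Lemma \ref{harnack} and Proposition \ref{growth}, $d_1$ and $r_1$ are constant up to a moderate factor over $\frac12D_1$. Hence that component has diameter at most $\Lambda r_1$. By (H), $\Sigma_2$ has diameter at most $\rho=\Lambda\delta^{\eps/n}r_1$. By the Cauchy estimates, the paths over $\frac12D_2$ have Euclidean length at most $\Lambda\rho$. Lemma \ref{box} gives $[P]_{\Lambda\rho}\le\Lambda\delta$, and then $|s|\le\Lambda\delta$ over $\frac12D_2$, in Catlin's coordinates at $z$. Applying (H) once more, $s/\delta$ and $w/\rho$ are negligible on $\Sigma_3$. The polydisc $|s|\le\delta/10$, $|w|\le\rho/\Lambda$ lies in $\Omega_1$. So $\Sigma_3$ is at negligible distance from $z$.
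\end{proof}

At points which are not wide, Bell's method can be rescaled.

\begin{proposition}\label{bell}
Let $h$ be a polynomial, $G=J\cdot h\circ f$, and $\eps>0$. If $r_1(z)\le\delta^\eps$, then with $t=\delta^{1-\eps/2}$ we have $|\partial^kG|\le C_k\delta^{-3}t^{-k}$ on $\Omega_1\cap B(z,t/2)$, for all $k$.
\end{proposition}

\begin{proof}
Take Catlin's coordinates of order $m\ge4/\eps$. If $[P]_{\delta^{\eps/2}}\le t$, then $r_1\gtrsim\delta^{3\eps/4}$, which is false. So $[P]_\rho=t$ for some $t^{1/2}\lesssim\rho\le\delta^{\eps/2}$. The map $(s,w)\mapsto\Gamma(\rho w)+tsN$ is an automorphism of $\C^2$ with constant Jacobian. It pulls $\Omega_1$ back to a domain of diameter $O(1/t)$. Along subsequences, $d_1/t$ converges smoothly to $2\Re s-P_\infty(w)$, where $P_\infty\ne0$ has no harmonic terms. The limit is of finite type. Apply Theorem \ref{known}(b) and (e), and scale back.
\end{proof}

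\section{The pulled back normal field}

Fix a wide curved point of $\Omega_1$ and a tube there, with $c\to0$. We work where $|\sigma|\le1/2$ and $|s|$ is moderate. The moderate bound on $|s|$ is arbitrary, and in this section the constants $\Lambda$ do not depend on it. Put
$$u=2\Re s-P(\sigma),\qquad N=\partial_s,\qquad v=e^\kappa d_2\circ f,\qquad Z=(f')^{-1}(e^{-\kappa}N_2).$$
Here $v$ is the corrected depth of $f$ in $\Omega_2$, normalized by $v(1,0)=1$. We call $u$ the height. Write $Z=a\partial_s+b\partial_\sigma$ and $p=Zu=a-P_\sigma b$. Since the point is wide, $\|X\|$ is within a factor $\Lambda$ of
\begin{equation}\label{tubenorm}
|Xu|/u+|X\sigma|\qquad\text{where }u\ge1 .
\end{equation}
Also $\lambda_1=\delta^{1+o(1)}$ on the tube, by \eqref{lap}. So $r_1$ is within a factor $\Lambda$ of $u^{1/2}$ where $u\le1$.

By \eqref{adef}, the normal part of $\bar\partial(e^{-\kappa}N_2)$ is negligible relative to $e^{-\kappa}N_2$. So is its tangential part, in the Kobayashi metric, because $d_2/r_2\lesssim d_2^{1/2}$. Thus $JZ/\mathfrak j(1,0)$ has moderate coefficients and is holomorphic up to a negligible error. Near regular points $Z$ itself is tame, $\bar\partial Z\approx0$ and $Zv\approx1$. By Proposition \ref{open}, given an appreciable distance, there is a point within that distance of any point where
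\begin{equation}\label{Zv}
\Lambda^{-1}\le v\|Z\|\le\Lambda .
\end{equation}

\subsection{The boundary of the tube}

\begin{lemma}\label{bdry}
The functions $J$ and $f$ are tame up to the boundary of the tube, and $|J|/\mathfrak j(1,0)$ is appreciable on the boundary.
\end{lemma}

\begin{proof}
Let $G$ be $J$ or a component of $Jf$. Apply Proposition \ref{bell} at height $\delta^\theta$, and the Cauchy estimates above that height. This gives $|\partial_s^kG|\le C_k\delta^{-C-2\theta k}$ down to the boundary, for every small $\theta>0$. Each $\sigma$ derivative costs at most a factor $1/u$, which is removed by an integration in $s$. So $G$ is tame.

Consider the segment of a line $\sigma=\mathrm{const}$, $\Im s=\mathrm{const}$ between the heights $\delta^{1.1\theta}$ and $\delta^\theta$. After a small displacement it contains a regular point. On it $J$ and $Jf$ are polynomials of degree $k$ up to $O(\delta^{\theta k-C})$. Outside boundedly many intervals of total length $\delta^{1.1\theta}$, we have $|J|\gtrsim\delta^{C+0.1\theta k}$. For large $k$, $f$ is therefore $C^1$ close there to a bounded rational map of bounded degree. On the exceptional intervals we use the Cauchy estimate. It follows that the image of the segment has bounded Euclidean length, so $\kappa$ changes by $O(1)$.

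Put $R=\delta^{-0.1\theta}$. Going down the segment, $d_2$ decreases by a factor at most $\Lambda R$, by Lemma \ref{harnack}. By Proposition \ref{growth}, $r_2$ decreases by a factor at most $\Lambda R^{1/2}$. On the other hand $d_1r_1$ decreases by $R^{3/2}$, up to a factor $\Lambda$. So $\mathfrak j$ decreases by a moderate factor at most.

Between the heights $1$ and $\delta^\theta$ the same two results show that $\mathfrak j$ decreases by at most $\delta^{-C\theta}$. Iterate, and let the first $\theta$ tend to $0$. We find that $\mathfrak j/\mathfrak j(1,0)$ is appreciable at height $\delta^c$, for each small $c>0$. If $J/\mathfrak j(1,0)$ were negligible at a boundary point, tameness would make it negligible near the point at height $\delta^c$ above it. This contradicts Proposition \ref{open}. Finally, $f=Jf/J$ is tame in a boundary strip of appreciable width, and above the strip by the Cauchy estimates.
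\end{proof}

Thus $Z$ is tame near the boundary, and the estimates above persist there. Since $f$ maps boundary to boundary, $p$ is real and nonnegative on $u=0$, up to a negligible error.

Call a field $V$ \emph{admissible} if its coefficients are tame and moderate, $\bar\partial V\approx0$, and $\Im(Vu)\approx0$ on $u=0$. The last condition says that the real part of $iV$ is tangent to the boundary. The fields $N$ and $Z$ are admissible. If $V,V'$ are admissible, so is $i[V,V']$. Let $y=\Im s$. The next lemma is the classical finite jet determination of infinitesimal CR automorphisms, with error terms.

\begin{lemma}\label{ode}
There is a real monic polynomial $\chi$, of bounded degree $K$ and with bounded coefficients, such that $\chi(\partial_y)(Vu)\approx0$ on the boundary for every admissible $V$. If $Vu\approx0$ there, then $V\approx0$ there.
\end{lemma}

\begin{proof}
In the coordinates $(y,\sigma)$ on $u=0$, put $X=\partial_\sigma-\frac i2P_\sigma\partial_y$. Then $[X,\bar X]=iP_{\sigma\bar\sigma}\partial_y$. For $q=Vu$ we have
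\begin{equation}\label{Xbar}
\bar Xq\approx-P_{\sigma\bar\sigma}\,V\sigma ,
\end{equation}
which proves the last claim. It also gives $\bar X(P_{\sigma\bar\sigma}^{-1}\bar Xq)\approx0$. The conjugate equation holds because $q$ is real.

Give $X,\bar X$ weight one and $T=[X,\bar X]$ weight two, and compute modulo derivatives of $q$ of lower weight. Then $X^2q\equiv\bar X^2q\equiv0$. Commuting $X^2$ with $\bar X^2$ gives $T(2\bar XX+T)q\equiv0$. Applying $X$ gives $T^2Xq\equiv0$, and likewise $T^2\bar Xq\equiv0$. Every derivative reduces to powers of $T$ applied to $q,Xq,\bar Xq,\bar XXq$. Hence all derivatives of weight five reduce to lower weight.

So the vector of derivatives of weight at most four satisfies a complete first order linear system, up to negligible errors. Its coefficients are bounded and independent of $y$. Let $\chi$ be the characteristic polynomial of the real matrix of $\partial_y$ at $\sigma=0$. Then $\chi(\partial_y)$ annihilates this vector at $\sigma=0$. By Gronwall's inequality in $\sigma$, it does so for all $\sigma$.
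\end{proof}

\subsection{Polynomial dependence on the normal variable}

\begin{proposition}\label{poly}
On the boundary and at all regular points, $Z$ agrees up to a negligible error with a field which is polynomial in $s$, with $\deg p\le2$ and $\deg b\le1$. The derivative $p_{ss}$ is a real constant $\le0$, up to a negligible error. If it is negligible, then $p$ and $b$ do not depend on $s$.
\end{proposition}

\begin{proof}
Among real monic polynomials with bounded coefficients such that $\chi(\partial_y)p\approx0$, take one of least degree. Suppose it has an appreciable root $\omega$. Write $\chi(t)=(t-\omega)\chi_1(t)$ and $Z_1=\chi_1(i\partial_s)Z$. By \eqref{Xbar}, $(\partial_y-\omega)Z_1\approx0$ on the boundary. We show that $Z_1\approx0$ there. Taking the real part of $\chi_1$ then contradicts minimality.

If $\Re\omega$ is appreciable, integrate the equation over a length $\log^2(1/\delta)/|\Re\omega|$. This length is moderate and $Z_1$ stays moderate, so $Z_1\approx0$.

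Otherwise, replacing $\omega$ by the root $\bar\omega$ if necessary, $\omega\approx i\beta$ with $\beta>0$ appreciable. Then $Z_1\approx e^{\beta s}V(\sigma)$ on the boundary. On a line $\sigma=\mathrm{const}$ consider
$$(J/\mathfrak j(1,0))^K\,\big(e^{-\beta s}Z_1-V(\sigma)\big).$$
It has no poles. On a half disc of moderate radius it is moderate, holomorphic up to a negligible error, and negligible on the diameter. By the two constants theorem it is negligible on the half disc of half the radius. Evaluate it at a regular point of height about $\log^2(1/\delta)/\beta$. There $Z_1$ is moderate, so $V(\sigma)\approx0$. Such points exist within any appreciable distance of any given $\sigma$. As $V$ is tame, $V\approx0$.

So all roots are negligible, and $Z$ agrees on the boundary with a polynomial $\tilde Z$ in $s$. The two constants theorem, applied to $J(Z-\tilde Z)$, gives the same at regular points. On the real axis $v\ge1/(\Lambda u)$, by Lemma \ref{harnack}. By \eqref{tubenorm} and \eqref{Zv}, $|p|\le\Lambda u^2$ and $|b|\le\Lambda u$ at nearby regular points. Here $u$ can exceed any moderate bound, which gives the bounds on the degrees.

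By \eqref{Xbar}, $\bar Xp_{ss}\approx0$. Since $p$ is real and nonnegative on the boundary, $p_{ss}$ is a constant $\le0$. If it is negligible, nonnegativity gives $p_s\approx0$, and \eqref{Xbar} gives $b_s\approx0$.
\end{proof}

From now on $Z$ denotes this polynomial field. We call the tube \emph{inverting} if $p_{ss}$ is appreciable.

\begin{proposition}\label{exchange}
If the tube is not inverting, then $b\approx0$.
\end{proposition}

\begin{proof}
Suppose that $b(\sigma_0)$ is appreciable, and put $F(s)=f(s,\sigma_0)$. By \eqref{tubenorm} and \eqref{Zv}, $\Lambda^{-1}\le v\le\Lambda$ wherever $u\ge1$. By Proposition \ref{growth}, $r_2$ is within a factor $\Lambda$ of a constant $\rho$ there.

Let $R$ be moderate. In $\Re s>0$ take the hyperbolic circle of length $R$ centered at $R^2$. To each point $s_0$ on it attach the cell $|s-s_0|<\frac12\Re s_0$, $|\sigma-\sigma_0|<\frac1{10}$. The function $\log|J|$ is plurisubharmonic and at most $\log(\Lambda\mathfrak j)$ near the cell. By Proposition \ref{open}, its mean over the cell is at least $\log(\mathfrak j/\Lambda)$. Jensen's inequality gives, for every holomorphic $h$ on $\Omega_2$,
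\begin{equation}\label{cell}
\int_{\rm cell}|J|^2|h\circ f|^2\,dV\ge\Lambda^{-1}\rho^2\,|d_2h|^2(F(s_0)).
\end{equation}
A given point belongs to the cells of an arc of bounded hyperbolic length only.

Suppose that $\rho$ is negligible. The images of the cells are reached from $F(R^2)$ by paths of Euclidean length at most $\Lambda\rho$. So $d_2$ is constant on them up to a factor $\Lambda$. By Lemma \ref{box} they lie in a set of volume at most $\Lambda(d_2\rho)^2$. Averaging \eqref{cell} with $h=1$ gives $R\le n\Lambda$.

Suppose that $\rho$ is appreciable. Take $h$ from Theorem \ref{known}(d) at $F(R^2)$. The function $\log|h\circ F|$ is subharmonic. Since $|\Delta\kappa|\lesssim\Delta|F|^2$ up to a negligible error, the mean of $\kappa$ over the circle differs from $\kappa(R^2)$ by $O(1)$. As $d_2=ve^{-\kappa}$, the mean of $\log|d_2h|\circ F$ is at least $-\log\Lambda$. Averaging \eqref{cell} gives $R\le\Lambda\int_{\Omega_1}|J|^2|h\circ f|^2=n\Lambda$.

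In both cases $\Lambda$ is independent of $R$, a contradiction.
\end{proof}

\begin{lemma}\label{normal}
Suppose that the tube $\Psi_1$ is not inverting. Then $v/u$ is constant up to a negligible error. Let $h_2(\sigma)=f(\Psi_1(1,\sigma))$, take $\nu_2$ for $h_2$ from Lemma \ref{tube}\textup{(a)}, and put
$$\Psi_2(s,\sigma)=h_2(\sigma)+\tfrac12d_2(h_2(0))\,(s-1)\,\nu_2(\sigma).$$
Then $f\circ\Psi_1=\Psi_2\circ\tilde f$, where $\tilde f\approx\mathrm{id}$ with all derivatives up to the boundary, for $|\sigma|\le1/4$ and $|s|$ moderate.
\end{lemma}

\begin{proof}
We have $b\approx0$. By \eqref{Xbar} and \eqref{Zv}, $p$ is a positive appreciable constant. So $f'N\approx p^{-1}e^{-\kappa}N_2$ at regular points, the error being measured in the norm of Lemma \ref{norm} with the values of $d_2,r_2$ at $(1,0)$. By Proposition \ref{open} and tameness this holds everywhere. Thus $v\approx u/p$, and $p\approx2$.

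By \eqref{lap}, $|(h_2')_\tau|\ge r_2/\Lambda$, so $\Psi_2'$ has a moderate inverse in that norm. Lift $f\circ\Psi_1$ through $\Psi_2$ along the lines $\sigma=\mathrm{const}$, starting from the identity on $s=1$. Then $\partial_s\tilde f\approx(1,0)$, so the lift exists and $\tilde f\approx\mathrm{id}$. It is tame. Indeed, locally its second component is a holomorphic function, with moderate derivatives, of the moderate tame map $(f-\mathrm{const})/r_2$. Its first component is then given by a linear equation.
\end{proof}

\section{Exclusion of inversions}

In an inverting tube we normalize the constant in $\kappa$ so that $p_{ss}=-2$. The identities in this section hold up to negligible errors. Put
$$D=[N,Z],\qquad\zeta=-\tfrac12Du,\qquad W=p+\zeta^2,\qquad Q=P_{\sigma\bar\sigma}|D\sigma|^2 .$$
By Proposition \ref{poly} and the reality of $p$ on the boundary,
\begin{equation}\label{basic}
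[D,N]=2N,\qquad N\zeta=1,\qquad2\Re\zeta=u,\qquad(D+\bar D)u=-2u,\qquad\bar D\zeta=Q/2 .
\end{equation}
The functions $W$ and $Q$ depend only on $\sigma$. Also $W\ge0$, being the value of $p$ at the boundary point $\zeta=0$.

The field $N$ is the normal of $\Omega_1$, scaled so that its derivative of the corrected depth $u$ is $1$. So near regular points all these quantities are intrinsic, and they can be continued along a path from one tube to the next. The remaining freedom is the scaling $(u,N,Z)\mapsto(u/t,tN,Z/t)$. It divides $\zeta$ and $Q$ by $t$, and $W$ by $t^2$.

\subsection{Conservation laws}
Assume that $Q$ is appreciable. Put $V=[D,Z]+2Z$, so that $[N,V]=0$. We use the computation behind the Jacobson--Morozov theorem. By induction on $k$,
$$(\operatorname{ad}N)^k(\operatorname{ad}Z)^kV=k!\prod_{j<k}(\operatorname{ad}D-j)\,V .$$
The field $(\operatorname{ad}Z)^kV$ is a constant multiple of an admissible field and is polynomial in $s$. By Lemma \ref{ode} its degree is less than $K$, so the left side vanishes for $k=K$. Hence
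$$Z=Z_*+\sum_{0\leq j<K}Z_j,\qquad[D,Z_*]=-2Z_*,\qquad[D,Z_j]=jZ_j .$$
The summands are fixed real combinations of the fields $(\operatorname{ad}D)^kZ$, so they are admissible. Moreover $[N,Z_j]=0$ and $[N,Z_*]=D$. Define functions of $\sigma$ by
$$\beta_j=\frac{Z_j\sigma}{D\sigma},\qquad W_j=Z_ju,\qquad A+iB=\frac{Z_*\sigma}{D\sigma}-\zeta,\qquad W_*=Z_*u+\zeta^2 .$$
Then $W=W_*+\sum W_j$, and all these summands are real.

Write $\partial_x=D+\bar D$ and $\partial_\theta=i(D-\bar D)$. By \eqref{basic}, the functions $Q,A,B$ are eigenfunctions of $\partial_x$ with eigenvalue $-2$. The eigenvalues of $W_*,\beta_j,W_j$ are $-4$, $j$, $j-2$. We also have
$$\bar D\beta_j=0,\quad\bar DW_j=-Q\beta_j,\quad\bar D(A+iB)=-Q/2,\quad\bar DW_*=-Q(A+iB).$$
Separating real and imaginary parts, we get $2W_*=QA$ and
\begin{gather*}
\partial_\theta A=2B,\qquad\partial_\theta B=Q-2A,\qquad\partial_\theta W_*=-2QB,\\
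\partial_\theta\beta_j=ij\beta_j,\qquad\partial_\theta W_j=-2Q\Im\beta_j .
\end{gather*}
Consequently, with $\tilde W_j=W_j+2B\Im\beta_j-jA\Re\beta_j$,
\begin{equation}\label{cons}
\partial_\theta(QA^3)=0,\qquad\partial_\theta(A^2+B^2+W_*)=0,\qquad\partial_\theta\tilde W_j=(j^2-4)A\Im\beta_j .
\end{equation}
The quantity $QA^3$ is appreciable. Otherwise $A$ would be negligible nearby, and then so would $B$ and $Q$. We call $A,B,W_*,W_j,\beta_j,Q,1/Q,1/A$ the \emph{data}. They are moderate.

\begin{lemma}\label{data}
Consider a path in inverting tubes, of bounded length in $(x,\theta)$. If the data are bounded by $\Lambda_0\ge2$ at its initial point, then they are bounded by $\Lambda_0^C$ on it. The constant $C$ depends only on the length.
\end{lemma}

\begin{proof}
The quantities $\beta_j$, $(QA^3)^{\pm1}$ and $A^2+B^2+W_*$ change by bounded factors. Let $S=1+\sup(|A|+|B|)$ along the path. By \eqref{cons}, $|\tilde W_j|$ and hence $|W_j|$ are at most $\Lambda_0^CS$. Since $W\ge0$, we have $-W_*\le\sum|W_j|$. The second law in \eqref{cons} gives $S^2\le\Lambda_0^CS$. So $A,B,W_j,W_*$ are bounded as claimed. Finally, $A^{-2}=2W_*/(QA^3)$ and $Q=(QA^3)/A^3$.
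\end{proof}

\subsection{Far points}
Call a point of an inverting tube \emph{far} if $Q$ is appreciable, $|\arg\zeta|\le\pi/4$, $|\zeta|$ is moderate, and $\log|\zeta|/\log\Lambda_0\to\infty$. Here $\Lambda_0\geq2$ bounds the data, in some scaling. The Euclidean quantity $|\zeta Nf|$ is independent of the scaling. It is bounded at far points, by the Cauchy estimate.

\begin{lemma}\label{move}
For every far point there is another far point, with $|\arg\zeta|\le\pi/8+o(1)$, at which $\zeta Nf$ has the same value up to $o(1)$.
\end{lemma}

\begin{proof}
By Proposition \ref{open} we may assume that the point $z$ is regular. Rescale so that $\zeta=\zeta_0$ has modulus one. Consider the segment $f(z)+\tau e^{-\kappa}N_2$, $0\le\tau\le1$, which has moderate Kobayashi length.

By Jensen's formula, \eqref{Dlow} and Lelong's lower bound for area, the zeros of $\mathcal D$ in a chart are covered by $O(\rho^{-2}\log(1/\delta))$ balls of radius $\rho$. The initial points whose segments meet one such ball form a set of measure at most $\Lambda\rho^3$. So, after a small displacement of $z$, the segment stays at an appreciable distance from the critical values. It then lifts to a path of regular points. Up to a negligible error in the velocity, this path is a trajectory of $Z+\bar Z$.

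Follow the path as long as $|\zeta-(\zeta_0^{-1}+\tau)^{-1}|\le1/100$ and the data, in the original scaling, are at most $\Lambda_0^{C_1}$. On this part $u\asymp1$, so the points are wide by Proposition \ref{growth}. They are curved, because $Q$ is appreciable and $\|D\|$ is moderate. Their tubes are inverting, because $p_{ss}$ is constant. So the identities above apply.

In the new scaling $Q$, $W$ and $\epsilon=A+iB+\sum\beta_j$ are $o(1)$, and
\begin{equation}\label{Zfar}
Z=(W-\zeta^2)N+(\zeta+\epsilon)(D+2\zeta N).
\end{equation}
By \eqref{basic} we get $\dot\zeta=-\zeta^2+o(1)$ and $\dot x+i\dot\theta=\zeta+\epsilon$. By Lemma \ref{data}, neither stopping condition is reached if $C_1$ is large. Thus $\zeta=(\zeta_0^{-1}+1)^{-1}+o(1)$ at $\tau=1$. The end point is far, and the argument of $\zeta$ has been halved.

The vector $Zf=e^{-\kappa}N_2$ has negligible Euclidean length, and $Nf$ is bounded. So \eqref{Zfar} gives $Df=-\zeta Nf+o(1)$. Also $Z(Nf)\approx-Df$. Hence the derivative of $\zeta Nf$ along the path is $-\zeta^2Nf-\zeta Df+o(1)=o(1)$.
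\end{proof}

\begin{proposition}\label{fall}
In an inverting tube there are a line $\sigma=\sigma_0$ and a moderate $\Lambda$ such that
$$d_2(f(s,\sigma_0))\le s^{-1+o(1)}\,d_2(f(1,\sigma_0))$$
whenever $s>1$ is moderate and $\log s/\log\Lambda\to\infty$.
\end{proposition}

\begin{proof}
We first show that $\zeta Nf\to0$ at far points. Let $S$ be the supremum of $\limsup|\zeta Nf|$ over all sequences of far points. Choose a sequence which almost attains $S$, and apply Lemma \ref{move}. Restrict $f$ to the line $\sigma=\mathrm{const}$ through the new point, rescale $\zeta$, and pass to a limit. All points of the sector $|\arg\zeta|<\pi/4$ at bounded hyperbolic distance from the new point are far.

A further limit gives a bounded holomorphic map $F$ on the sector with $|\zeta F'|\le S$, and with equality at an interior point. By the maximum principle $\zeta F'$ is constant. Since $F$ is bounded, $S=0$.

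If $Q$ is appreciable on some line, we take that line. Otherwise $b$ does not depend on $s$, and $Zf\approx0$ gives $|\zeta Nf|\le\Lambda/|\zeta|$ for large $\zeta$. In both cases $s|Nf|=o(1)$ when $\log s/\log\Lambda\to\infty$, while $s|Nf|$ is always bounded. Hence $\kappa$ changes by $o(\log s)$ between $1$ and $s$. Finally $v\le\Lambda u/|p|\le\Lambda/s$, by \eqref{tubenorm} and \eqref{Zv}.
\end{proof}

\begin{proposition}\label{noinv}
There are no inverting tubes.
\end{proposition}

\begin{proof}
Fix a moderate $R$ which exceeds every fixed power of the bounds $M$ used below. Call $z$ \emph{falling} if
$$d_2\big(f(z+Rd_1(z)N_1(z))\big)\le R^{-1/2}d_2(f(z)).$$
By Proposition \ref{fall} and the pigeonhole principle, an inverting tube contains falling points. They can be chosen with $d_1$ larger, and $d_2$ smaller, than at the base point by any prescribed moderate factor.

Suppose that $z_0$ is falling. Among falling points with $d_2\le d_2(f(z_0))$, choose $z$ whose depth is at least half the supremum. By Theorem \ref{known}(a), this depth lies between two fixed powers of $d_1(z_0)$. Let $z'$ be given by Lemma \ref{caps}. By Lemma \ref{harnack}, the values of $d_2$ at $z$ and $z'$ agree up to a factor $M$, and $z'$ is falling up to a factor $M$. There are three cases.

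If $z'$ is wide and its tube is inverting, we get a falling point which contradicts the choice of $z$.

If $z'$ is wide and its tube is not inverting, then $d_2/d_1$ is almost constant along the normal, by Lemma \ref{normal}. This is a contradiction.

Suppose that $r_1(z')$ is negligible. By Proposition \ref{open} we may assume $|J(z')|\ge\mathfrak j/M$. By Proposition \ref{bell}, on the relevant part of the complex normal line, $J$ is a polynomial of bounded degree up to $o(|J(z')|)$. So $|J|\gtrsim|J(z')|$ at some point $z''$ of this line at bounded hyperbolic distance from $z'+Rd_1N_1$. Thus $\mathfrak j(z'')\ge\mathfrak j(z')/M$. From $z'$ to $z''$ the product $d_1r_1$ increases by a factor at least $R/M$. By Lemma \ref{harnack} and Proposition \ref{growth}, $r_2$ increases by a factor at most $MR^{1/2}$. Hence $d_2$ increases by at least $R^{1/2}/M$, again a contradiction.
\end{proof}

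\section{Boundary regularity}

\begin{proposition}\label{reflect}
There is $c>0$ with the following property. If $z$ is close to $\partial\Omega_1$, $r_1\ge\delta^c$ and $\lambda_1r_1^2/d_1\ge\delta^c$ at $z$, then $|\partial^kf(z)|\le C_k\delta^{-(1-c)k}$ for all $k$.
\end{proposition}

\begin{proof}
Given $c$ and $z$, take the tube $\Psi_1$ of Lemma \ref{tube}(b). Put $R=\delta^{-10c}$, and define $\Psi_2$ as in Lemma \ref{normal}. We claim that for some fixed $c$, and all such $z$ close to the boundary,
\begin{equation}\label{close}
f\circ\Psi_1=\Psi_2\circ\tilde f,\qquad\|\tilde f-\mathrm{id}\|_{C^2}\le1/R
\end{equation}
on the part $|\sigma|\le1/4$, $|s|\le R$ of $\overline\Omega_1$. Otherwise there are counterexamples with $c\to0$ and $\delta\to0$ as fast as we please. They form a wide curved sequence, for which $R$ is moderate. This contradicts Proposition \ref{noinv} and Lemma \ref{normal}.

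Fix such a $c$ and use the variable $t=s/R$. In the coordinates $\Psi_i$ the domains have defining functions $\rho_i=2\Re s-P_i(\sigma)+o(1)$, with errors small in every $C^k$ norm in $(t,\sigma)$. By \eqref{close} and interpolation, $P_2$ is, like $P_1$, equal to $|\sigma|^2+o(1)$ in every $C^k$ norm. The slopes $\varpi_i=-\partial_\sigma\rho_i/\partial_s\rho_i$ of the complex tangents are therefore $\bar\sigma+o(1)$. Hence
$$\mathcal M=\{(t,\sigma,\varpi):\rho_2=0,\ \varpi=\varpi_2\}\subset\C^3$$
is smoothly close to the totally real space $\{\Re t=0,\ \varpi=\bar\sigma\}$.

Fix $|\sigma|\le1/8$, and let $U=\{|t|<1:\rho_1>0\}$. Extend $\varpi_1$ from the arc $\rho_1=0$ to a function $\tilde\varpi$ on $U$ whose $\bar\partial$ vanishes to infinite order on the arc. Let $\varpi^*$ be the slope of $\tilde f'(\tilde\varpi\partial_s+\partial_\sigma)$. Put $\hat F=(\tilde f_1/R,\tilde f_2,\varpi^*)$. By \eqref{close}, $\hat F$ is uniformly Lipschitz in $t$. It maps the arc into $\mathcal M$, and $\bar\partial\hat F$ vanishes to infinite order there.

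Straighten the arc and $\mathcal M$ to $\mathbb R$ and $\mathbb R^3$, by diffeomorphisms with uniformly bounded derivatives whose $\bar\partial$ vanishes to infinite order on them. The distance from $\hat F$ to $\mathcal M$ is at most a constant times the distance to the arc. By the Cauchy estimates, the derivatives of $\hat F$ grow at most polynomially towards the arc. So the straightened map is real on the arc, and its $\bar\partial$ is uniformly flat there. After reflection its $\bar\partial$ is bounded in every $C^k$ norm. By interior regularity, $\hat F$ is bounded in every $C^k$ norm for $|t|\le1/2$.

The Cauchy estimates in $\sigma$ now bound all derivatives of $f\circ\Psi_1$ in $(t,\sigma)$ at $z$. The coordinates $(t,\sigma)$ are bounded holomorphic functions on a Euclidean ball about $z$ of radius $\asymp\delta_*R\ge\delta^{1-2c}$. The estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
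Let $h$ be a polynomial and $G=J\cdot h\circ f$. Let $c$ be given by Proposition \ref{reflect}. Along any curved sequence,
$$|\partial^kG|\le C_k\,d_1^{-3-(1-c/2)k}.$$
This follows from Proposition \ref{bell} where $r_1\le d_1^c$, and from Proposition \ref{reflect} elsewhere. By Lemma \ref{select}, $d_1^{4+(1-c/2)k}|\partial^kG|$ is bounded on all of $\Omega_1$. Integrating along normals, the derivatives of $G$ of order less than $ck/2-5$ are bounded. Since $k$ is arbitrary, $G\in C^\infty(\overline\Omega_1)$.

By \eqref{Dlow} and (H), within distance $\delta^2$ of any point of depth $\delta$ there is a point where $|J|\ge\delta^C$. So $J$ vanishes to infinite order at no boundary point. Theorem \ref{known}(c), applied to the components of $f$, completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Along each inner normal, $d_2\circ f$ vanishes to a finite order, by Theorem \ref{known}(a). Since $f$ is Lipschitz, $d_2\circ f$ is comparable to the corrected depth there. Lemma \ref{harnack} shows that the order is one. So $\partial(d_2\circ f)=\mu\,\partial d_1$ on $\partial\Omega_1$, with $\mu$ smooth and positive. This proves the first claim. Comparing Levi forms gives $\lambda_2|f'L|^2=\mu\lambda_1$, and $|J|=\mu|f'L|$. This proves the second.
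\end{proof}

\end{document}
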